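# Monodromy of exponential sums and differential Galois groups: a general comparison theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of exponential sums defined over $\mathbb Z$ has a geometric monodromy group for each prime $p$. The corresponding exponential integrals have a differential Galois group $G$. In 1990 Katz raised the problem of comparing these groups, and treated one-variable Fourier transforms. We solve the problem for all families, in any number of parameters, with no hypothesis of purity, nondegeneracy or reductivity. For all large $p$ the monodromy group is a subgroup of $G$, and its identity component is generated by the unipotent elements of $G$. The whole group is given by a formula in terms of critical values. If $G^0$ is semisimple, the two groups are equal.

## 1. Introduction

### 1.1. The problem

Let $R\subset\mathbb C$ be a finitely generated ring, for instance $\mathbb Z$. Let $S$ be a smooth affine $R$-scheme with geometrically connected fibres of dimension $d$. A *family* consists of an affine morphism $\pi\colon X\to S$ of finite type, a function $f$ on $X$, and finitely many units $u_j$ on $X$. It gives exponential sums and exponential integrals
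$$\sum_{x\in X_s(k)}\psi(f(x))\prod_j\chi_j(u_j(x)),\qquad\qquad\int e^{f}\prod_ju_j^{\alpha_j}\,\omega .$$

Let $\alpha=(\alpha_j)$, with $\alpha_j\in\mathbb Q/\mathbb Z$, have order $m$, and put $R_\alpha=R[1/m,\zeta_m]$. Choose a prime $\ell$ and an isomorphism $\iota\colon\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $\mathcal L_\alpha$ be the Kummer sheaf on $X\otimes R_\alpha[1/\ell]$ whose complex local system is spanned by $u^\alpha=\prod u_j^{\alpha_j}$.

A *reduction* of a ring is a pair $v=(\phi,\psi)$, where $\phi$ is a homomorphism to a finite field $k$ and $\psi$ is a nontrivial additive character of $k$. We write $p$ for the characteristic of $k$. Under a reduction of $R_\alpha[1/\ell]$, the sheaf $\mathcal L_\alpha$ has trace function $\prod\chi_j(u_j)$, and all tuples of multiplicative characters arise in this way. For a degree $i$, put
$$\mathcal F_v=R^i\pi_!\bigl(\mathcal L_\psi(f)\otimes\mathcal L_\alpha\bigr)\ \text{ on }S_\phi,\qquad\qquad\mathcal V=\mathcal H^i\pi_!\bigl(e^f\otimes u^\alpha\bigr)\ \text{ on }S_{\mathbb C}.$$
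On dense open sets, $\mathcal F_v$ is lisse and the holonomic module $\mathcal V$ is an integrable connection. If $\pi$ is smooth of relative dimension $\nu$, then $\mathcal V$ is generically dual to the Gauss–Manin connection on $H^{2\nu-i}_{\rm dR}(X/S,\,d+df+\sum\alpha_j\,du_j/u_j)$.

Let $G_v$ be the geometric monodromy group of $\mathcal F_v$, which governs the distribution of the sums by Deligne's theorem [De80]. Let $G$ be the differential Galois group of $\mathcal V$. The comparison problem, which goes back to Katz [Ka90a, Ka90b], is the following.

> *How does $G_v$ vary with $p$? For large $p$, is it determined by the differential equation?*

### 1.2. Previous results

For $f=0$ the answer is classical, by specialization of the tame fundamental group [SGA1, XIII]. In general the sheaves are wildly ramified, and they do not come from one sheaf over $R$.

Katz and Laumon [KL] proved that the rank and an open set of lissity are independent of $p$ for large $p$. For the groups, the best general result I know is Katz's comparison theorem [Ka90a, Ch. 14]. It concerns one-variable Fourier transforms, that is, a single parameter $s$ and a phase $s\,h(x)$, with $G$ reductive.

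Other cases were obtained by determining both groups. Examples are the Kloosterman and hypergeometric families [Ka87, Ka88, Ka90a] and Kloosterman sheaves for reductive groups [FG, HNY]. Quantitative sheaf theory [QST] gives equidistribution as $p\to\infty$ once the groups $G_v$ are known.

### 1.3. New results

For a linear algebraic group $H$, let $H^u$ be the subgroup generated by its unipotent elements. It is the intersection of the kernels of all characters of $H^0$, so $H^0/H^u$ is a torus. If $H$ is reductive, then $H^u=[H^0,H^0]$.

**Theorem A.** *For every family there is a nonempty open set $U\subset S$ with the following property. Let $i,\alpha,\ell,\iota$ be arbitrary, and let $v$ be any reduction of $R_\alpha[1/\ell]$ with $U_\phi\neq\emptyset$. Then $\mathcal F_v$ is lisse on $U_\phi$, and $\mathcal V$ is a connection on $U_{\mathbb C}$ of the same rank $n$. In suitable bases,*
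$$G_v\subset G\subset\mathrm{GL}_n\qquad\text{and}\qquad G_v^0=G^u .$$

For $R=\mathbb Z$ this excludes a finite set of primes, which depends neither on $\ell$ nor on the multiplicative characters.

Now fix $i$ and $\alpha$. Let $M\subset G$ be the topological monodromy group of $\mathcal V$, and let $\Xi=\mathrm{Hom}(G^0,\mathbb G_m)$.

**Theorem B.** *After shrinking $U$, there exist*

- *a ring $R'\subset\mathbb C$, finite étale over $R_\alpha[1/r]$ for some $r\ne0$,*
- *a finite étale Galois cover $U'\to U_{R'}$ with geometrically connected fibres over $R'$, and*
- *an injective homomorphism $\Xi\to\mathcal O(U')$, $\xi\mapsto g_\xi$,*

*with the following properties.*

1. *On $U'_{\mathbb C}$ the connection $\mathcal V$ has Galois group $G^0$, and the rank-one connection attached to $\xi$ has the solution $\exp(g_\xi)$.*
2. *Let $\ell,\iota$ be arbitrary and let $v$ be any reduction of $R'[1/\ell]$. Put $\Xi_v=\{\xi:g_\xi=0\text{ on }U'_\phi\}$, a subgroup containing $p\,\Xi$. Then, in suitable bases,*
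$$G_v=M\cdot\bigcap_{\xi\in\Xi_v}\ker\xi .$$

*In particular, if $G^0$ has no nontrivial character, for example if it is semisimple, then $G_v=G$.*

Up to a constant, each $g_\xi$ is a rational linear combination of critical values of $f$ on the fibres of $\pi$. Here "critical values" means the branches of the bifurcation set $Z$ given by Lemma 2.1.

One cannot replace $\Xi_v$ by $p\,\Xi$. For $\sum_{x^2=2}\psi(s(1+x))$ we have $G=\mathbb G_m^2$, while $G_v$ has order $p$ or $p^2$ according as $p$ is split or inert in $\mathbb Q(\sqrt2)$.

We also obtain a Sato–Tate law as $p\to\infty$, valid in particular over prime fields.

**Corollary C.** *Let $R$ lie in a number field and fix $i,\alpha,\ell,\iota$. Suppose that the sheaves $\mathcal F_v|U_\phi$ are $\iota$-pure of weight $w$, and let $\Theta_s$ be their unitarized Frobenius classes. Then $G$ is reductive. There are a maximal compact subgroup $\mathsf K$ of $G$, contained in $\mathrm U(n)$ in a suitable basis, and elements $\gamma_v\in\mathrm U(n)$ normalizing $\mathsf K$, such that*
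$$\frac1{\#U_\phi(k)}\sum_{s\in U_\phi(k)}\Phi(\Theta_s)-\int_{\mathsf K}\Phi(\gamma_vg)\,dg\longrightarrow0\qquad(p\to\infty)$$
*for every continuous class function $\Phi$ on $\mathrm U(n)$.*

The translation by $\gamma_v$ is necessary, since a family can be multiplied by a constant Gauss sum. We do not make the finite sets of excluded primes explicit.

### 1.4. Method

The starting point is Ebadi's study [Eb] of one family of Kloosterman type. He restricts it to rays, where stationary phase splits the wild monodromy into exponentials of critical values. This identifies the determinant, and with it the group $\{g:(\det g)^p=1\}$. He also uses that the monodromy group of a generic ray is normal in the ambient group.

An arbitrary parameter space has no rays, but every family lies on the ray of phases $tf$. The groups $G$ and $G_v$ all embed in one Tannakian group $\mathcal G$ attached to this ray (§3). We show that $G$ is normal in $\mathcal G$, and prove Theorem A by comparing invariants (§4). Stationary phase along the ray then shows that *every* character of $G^0$ is an exponential of critical values (§5). This gives Theorem B (§6).

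The use of additive convolution follows Katz [Ka90a, Ch. 12–14]; see also [KS, FJ]. Relative versions of that category appear in [GP].

## 2. Conventions and tools

Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$, complexes are bounded and constructible, and functors are derived. A complex is *lisse* if its cohomology sheaves are. ULA means universally locally acyclic.

The six operations on holonomic $D$-modules are named so that the Riemann–Hilbert functor $\mathrm{RH}$ commutes with them. Degrees are normalized so that connections lie in degree $0$. We write $e^g$ for the connection with horizontal section $\exp g$.

A *base* is a regular integral separated scheme, flat and of finite type over $\mathbb Z$. We localize $R$ so that $S$ is a base. Whenever we shrink $S$, we localize $R$ so that all fibres remain nonempty. Shrinking does not change $G$, $M$ or $G_v$.

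We use the following known results.

**(T) Tameness** [SGA1, XIII; SGA4½, Th. finitude, Appendice]. Let $j\colon Y\to\overline Y$ be the complement of a relative normal crossings divisor in a smooth scheme over a base $B$. Every lisse sheaf $L$ on $Y$ is tame along the divisor. The complexes $j_!L$ and $j_*L$ are ULA over $B$. If the divisor is smooth, $R^0j_*L$ is lisse on it and commutes with base change. If $\overline Y$ is proper over $B$, the compactly supported direct image of $L$ on $B$ is lisse. If moreover the fibres are geometrically connected, $L$ has the same geometric monodromy group on all of them.

**(HS) Relative perversity** [HS, Theorems 1.9 and 1.10]. Let $Y$ be separated and of finite type over a base with generic point $\eta$. The ULA complexes with perverse fibres form the heart of a t-structure on ULA complexes. Restriction from this heart to $\mathrm{Perv}(Y_\eta)$ is exact and fully faithful, and its image is stable under subquotients.

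**(W) Weights.** On a smooth geometrically connected variety over a finite field:

- the identity component of a geometric monodromy group has a radical which is unipotent, so it is generated by unipotent elements [De80, 1.3.8];
- an irreducible lisse sheaf is $\iota$-pure [La, VII.7; De12, 1.6];
- an $\iota$-pure lisse sheaf is geometrically semisimple [De80, 3.4.1].

Also, the cohomology of a smooth projective curve with coefficients in the middle extension of a pure sheaf is pure [De80, 3.2.3].

**(Mo) Decomposition theorem** [Mo, §19.4]. The direct image of a semisimple algebraic holonomic $D$-module under a projective morphism has semisimple cohomology modules.

**(H) Toric envelopes** ([AMP, Theorem 3.1], following Hrushovski [Hr]). Every closed subgroup $H\subset\mathrm{GL}_n(\mathbb C)$ lies in a closed subgroup of the form $\widetilde H=T\cdot H$, with $T$ a torus, which is defined by polynomials of degree at most $(4n)^{3n^2}$ in the matrix entries.

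In (H) we have $\widetilde H^u\subset H$. Indeed, $\widetilde H/H$ is homogeneous under a torus, so every morphism $\mathbb A^1\to\widetilde H/H$ is constant.

Let $Z\subset\mathbb A^1_B$ be closed and finite étale over $B$. A complex is *adapted* to $Z$ if it is lisse on $Z$ and on its complement. The next lemma is a form of the uniformity theorem of [KL, §3].

**Lemma 2.1.** *Let $B$ be a base, let $g\colon Y\to\mathbb A^1_B$ be separated and of finite type, and fix a stratification of $Y$. After shrinking $B$, there is $Z$ as above with the following property. For every $\ell$, every étale $B'\to B[1/\ell]$, and every complex $K$ on $Y_{B'}$ which is lisse on the strata, $g_!K$ is adapted to $Z$.*

*Proof.* Consider first a morphism from $Y$ to any base $C$. Apply resolution of singularities over the generic point of $C$, and spread out. Over a dense open subset of $C$, the stratification then has a refinement whose strata are complements of relative normal crossings divisors in smooth proper schemes. By (T) and excision, all the compactly supported direct images in question are lisse over this open set.

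Apply this to $C=\mathbb A^1_B$, and let $Z$ be the reduced complement of the open set. Shrink $B$ so that $Z$ is finite étale. Apply the same argument to the components of $Z$, and shrink $B$ again. ∎

## 3. One Tannakian group for all characteristics

### 3.1. The category

Let $B$ be a base on which $\ell$ is invertible, and let $\mathrm{pr}\colon\mathbb A^1_B\to B$ be the projection. Call a complex on $\mathbb A^1_B$ *good* if it is ULA over $B$ and lisse outside a closed set $Z$ which is finite over $B$. We then say it is *singular in* $Z$.

If $Z$ is finite étale, then by (T) and excision a complex is good and singular in $Z$ exactly when it is adapted to $Z$. In general $Z$ is closed in $\mathbb P^1_B$ and misses $\infty$. So by (T), a good complex $A$ is tame at $\infty$ on every fibre, and $\mathrm{pr}_!A$ is lisse.

Write $A*A'=\mathrm{sum}_!(A\boxtimes_BA')$ for additive convolution.

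**Lemma 3.1.** *Let $A$ and $A'$ be good, singular in $Z$ and $Z'$ respectively.*

1. *$A*A'$ is good and singular in $Z+Z'$.*
2. *The relative dual $\mathbb DA$, the relative perverse cohomology objects ${}^pH^iA$, and their subquotients in the heart of* (HS) *are good and singular in $Z$.*

*Proof.* (1) Let $C$ be the extension by zero of $A(x)\otimes A'(z-x)$ to $\mathbb P^1_x\times\mathbb A^1_z$ over $B$. Its direct image on $\mathbb A^1_z$ is $A*A'$.

The loci $x\in Z$ and $z-x\in Z'$ are finite over $\mathbb A^1_z$, so they are closed and miss $x=\infty$. By (T), near $x=\infty$ the complex $C$ is ULA over both $\mathbb A^1_z$ and $B$. On $\mathbb A^2_B$ it is an external product, hence ULA over $B$. Over $z\notin Z+Z'$, one of the two factors is locally lisse, so $C$ is ULA over the $z$-line there. Proper direct images preserve the ULA property, and (1) follows.

(2) These complexes are ULA, by (HS) and the stability of that property under duality. Lissity on $Y=\mathbb A^1_B\setminus Z$ needs comment only for subquotients. Since $\pi_1(Y_\eta)\to\pi_1(Y)$ is surjective, a subquotient on $Y_\eta$ of a lisse sheaf on $Y$ extends to a lisse sheaf on $Y$. By full faithfulness in (HS), this is its only extension in the heart. ∎

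Let $j\colon\mathbb G_m\to\mathbb A^1$ be the inclusion. Put $\mathbf 1=j_*\overline{\mathbb Q}_\ell(1)[1]$ and $\Pi A=A*\mathbf 1$. The natural map $\mathbf 1\to\delta_0$ has constant cone, and $\mathrm{pr}_!\mathbf 1=0$. Hence $\mathrm{pr}_!\Pi A=0$, and the cone of $\Pi A\to A$ is a shifted twist of $\mathrm{pr}^*\mathrm{pr}_!A$.

For a field $\Omega$ embeddable in $\mathbb C$, let $\mathcal P(\Omega)$ be the category of perverse sheaves $A$ on $\mathbb A^1_\Omega$ with $\mathrm{pr}_!A=0$. It has the following properties.

- It is an abelian subcategory, and it contains the perverse cohomology of every complex killed by $\mathrm{pr}_!$.
- The functor $\Pi$ is perverse t-exact.
- $(\mathcal P(\Omega),*)$ is Tannakian, with unit $\mathbf 1$ and dual $\Pi([-1]^*\mathbb DA)$.

For analytic sheaves over $\mathbb C$ this is known, up to Verdier duality: see [Ka90a, Ch. 12], [KS, §4.2] and [FJ, Ch. 2]. Each assertion can be checked after extension to $\mathbb C$ and analytification. For rigidity, note that the internal Hom is $\Pi\,\mathrm{sum}_*([-1]^*\mathbb DA\boxtimes A')$ by adjunction, and that this commutes with both operations.

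Let $\mathcal P(B)$ be the category of good complexes whose generic fibre lies in $\mathcal P(\eta)$. By (HS) they are perverse on every fibre. By (HS) and Lemma 3.1, $\mathcal P(B)$ is a full Tannakian subcategory of $\mathcal P(\eta)$, stable under subquotients.

### 3.2. Realizations

Take $B=S$, with $1/\ell\in R$. For a reduction $v$ of $R$, put
$$E_v(A)=\mathrm{pr}_!\bigl(A_\phi\otimes\mathcal L_\psi(x)\bigr),\qquad E_{\rm dR}(A)=\mathrm{pr}_!\bigl(\mathrm{RH}(A_{\mathbb C})\otimes e^x\bigr).$$

**Lemma 3.2.** *These are exact tensor functors from $\mathcal P(S)$ to lisse sheaves on $S_\phi$ and to connections on $S_{\mathbb C}$. If $K$ is good and $E$ is either functor, then*
$$\mathcal H^iE(K)=E({}^pH^i\Pi K).$$
*In particular, $\mathcal H^iE_v(K)$ and $\mathcal H^iE_{\rm dR}(K)$ have the same rank.*

*Proof.* By the Künneth formula, both functors are symmetric monoidal from $*$ to $\otimes$. They kill complexes pulled back from $S$, so $E(\Pi K)=E(K)$ and $E(\mathbf 1)$ is the unit. Thus $E(A)$ is dualizable for $A\in\mathcal P(S)$.

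A dualizable $\ell$-adic complex is lisse. In the de Rham case, the Verdier dual of $E(A)$ is dualizable for the derived tensor product over $\mathcal O$. It is therefore a perfect complex of $\mathcal O$-modules, and its cohomology modules are connections.

The fibre $A_s$ is perverse, and tame or regular at $\infty$. Its twist is then totally wild or purely irregular at $\infty$, so its cohomology with and without supports agree. By affine vanishing, this cohomology lies in degree $0$. Hence $E(A)$ lies in degree $0$, which gives exactness and the displayed formula. Both ranks equal the categorical dimension of ${}^pH^i\Pi K$. ∎

Fix $P\in\mathcal P(S)$ and a point $s_0\in S(\mathbb C)$ above the generic point $\eta$. Let $\langle P\rangle$ be the Tannakian category generated by $P$, with fibre functor $\omega(Q)=E_{\rm dR}(Q)_{s_0}$. Put $V=\omega(P)$, and let $\mathcal G\subset\mathrm{GL}(V)$ be the Tannakian group.

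The differential Galois group $G$ of $E_{\rm dR}(P)$ is a closed subgroup of $\mathcal G$. A geometric stalk of $E_v$ is another fibre functor, and it is isomorphic to $\omega$ because $\mathbb C$ is algebraically closed. We obtain a homomorphism $\pi_1(S_\phi)\to\mathcal G(\mathbb C)$, well defined up to conjugacy. So the geometric monodromy group $G_v$ of $E_v(P)$ is also a subgroup of $\mathcal G$.

## 4. The identity component

Fix $S/R$, no longer assuming $1/\ell\in R$, and a closed set $Z\subset\mathbb A^1_S$ finite over $S$. We say that a statement holds *uniformly* if there is a nonzero $r\in R$ such that it holds for

- all $\ell$ and $\iota$,
- all étale $R[1/r\ell]$-algebras $R'\subset\mathbb C$,
- all objects of $\mathcal P(S_{R'})$ under consideration, and
- all reductions $v$ of $R'$.

In proofs we write $S$ for $S_{R'}$.

**Lemma 4.1.** *There is a dense open set $S^\circ\subset S$ such that, uniformly for $Q$ singular in $Z$,*
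$$\dim H^i_c(S^\circ_{\bar k},E_vQ)=\dim H^i_c(S^\circ_{\mathbb C},E_{\rm dR}Q)\quad\text{for all }i.$$
*In particular, the geometric coinvariants of $E_vQ$ and the differential Galois coinvariants of $E_{\rm dR}Q$ have the same dimension.*

*Proof.* Choose $S^\circ$ over which $Z$ is finite étale. There $Q$ is adapted to $Z$. Let $a\colon\mathbb A^1_{S^\circ}\to\mathbb A^1_R$ be the projection. By Lemma 2.1, $a_!Q$ is good, uniformly. By the projection formula, $E(a_!Q)=R\Gamma_c(S^\circ,EQ)$ for both realizations. Apply Lemma 3.2 with base $\operatorname{Spec}R'$. The last assertion is the case $i=2d$. ∎

**Lemma 4.2.** *Let $Z$ be finite étale over $S$, and let $Q$ be a simple object singular in $Z$. Then $E_{\rm dR}Q$ is semisimple. Uniformly, $E_vQ$ is geometrically semisimple.*

*Proof.* Let $j\colon Y\to\mathbb A^1_S$ be the complement of $Z$. Choose $r$ so that $S$ and $Y$ have relative normal crossings compactifications over $R[1/r]$.

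Since $\Pi$ is exact, $Q\cong\Pi A$ for some simple subquotient $A$ of $Q$ in the heart of (HS). Then $EQ=EA$. By the classification of simple perverse sheaves on $\mathbb A^1_\eta$, together with (T) and (HS), there are two cases.

*Case 1: $A$ is an irreducible lisse sheaf $L$ on a component of $Z$.* Finite étale direct and inverse images preserve semisimplicity. The sheaf $\mathrm{pr}_*L$ is therefore semisimple on $S$. It is semisimple on $S_{\mathbb C}$ by Clifford's theorem, and on $S_{\bar k}$ by (T). So $L$ is geometrically semisimple on both fibres. Finally, $EA$ is the finite étale direct image of a rank-one twist of $L$.

*Case 2: $A=(R^0j_*L)[1]$, with $L$ irreducible and lisse on $Y$.* As before, $L$ is semisimple on $Y_{\mathbb C}$ and on $Y_{\bar k}$.

Up to shift, $\mathrm{RH}(A_{\mathbb C})\otimes e^x$ is a semisimple holonomic module. Near $x=\infty$ it is a regular connection twisted by $e^x$, so its $!$- and $*$-extensions to $\mathbb P^1\times S_{\mathbb C}$ agree. They thus equal its intermediate extension, which is semisimple. Now apply (Mo).

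On $Y_\phi$, the sheaf $L$ is geometrically isomorphic to the direct sum of its arithmetic constituents $L_b$. These are $\iota$-pure by (W). So $E_vA$ is geometrically the direct sum of the lisse sheaves $\mathrm{pr}_!((R^0j_*L_b)[1]\otimes\mathcal L_\psi)$. The stalk of such a sheaf at $s$ is $H^1$ of $\mathbb P^1$ with coefficients in the middle extension of $L_{b,s}\otimes\mathcal L_\psi$. By (W), each summand is pure, hence geometrically semisimple. ∎

**Lemma 4.3.** *In the setting of §3.2, let $W$ be a representation of $\mathcal G$.*

1. *The subspace $W^G$ is stable under $\mathcal G$.*
2. *If $G$ acts trivially on $W$, then so does $G_v$, for every $v$.*

*Proof.* Write $W=\omega(Q)$. Let $F$ be the fraction field of $R$, and let $a\colon\mathbb A^1_{S_F}\to\mathbb A^1_F$ be the projection. Put
$$C={}^pH^{2d}(a_!Q_F)(d)\in\mathcal P(F).$$
The complex $Q_F[d]$ is perverse, and $a$ is smooth with geometrically connected fibres. By [BBD, 4.2.6.2], the map $Q_F[d]\to a^*C[d]$ is surjective.

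Its generic fibre defines a quotient $W'$ of the $\mathcal G$-module $W$. The group $G$ acts trivially on $W'$, because $E_{\rm dR}(a^*C)$ is constant. The complex $a_!Q$ is good over a localization of $R$, so Lemma 3.2 gives
$$\dim W'=\dim E_{\rm dR}(C)=\dim H^{2d}_c(S_{\mathbb C},E_{\rm dR}Q)=\dim W_G .$$
Thus $W_G=W'$ is a quotient $\mathcal G$-module. Applying this to $W^\vee$ gives (1).

If $G$ acts trivially, then $Q_\eta\cong(a^*C)_\eta$. The two pullbacks of $Q$ to the base $S\times_RS$ then have isomorphic generic fibres. By (HS) they are isomorphic. Apply $E_v$ and restrict to $S_{\bar k}\times\{s\}$. This shows that $E_vQ$ is geometrically constant, which is (2). ∎

**Lemma 4.4.** *Let $H\subset H'\subset\mathcal G$ be subgroups, and let $W$ be a representation of $\mathcal G$ with semisimplification $W^{\rm ss}$. Suppose that $W^{\rm ss}$ is semisimple under $H$, and that $H$ and $H'$ have the same invariants in $\mathrm{Hom}(W^{\rm ss},W)$. Then every $H$-stable line in $W$ is $H'$-stable.*

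*Proof.* By the Jordan–Hölder theorem, such a line is isomorphic to a direct summand of the $H$-module $W^{\rm ss}$. It is therefore the image of an $H$-map $W^{\rm ss}\to W$. By hypothesis this is an $H'$-map. ∎

**Theorem 4.5.** *Let $Z$ be finite étale over $S$, and let $n\ge1$. For every object $P$ singular in $Z$, the group $G$ is normal in $\mathcal G$. Uniformly for such $P$ of dimension at most $n$, we have $G_v\subset G$ and $G_v^0=G^u$.*

*Proof.* The quotient of $\mathcal G$ by its unipotent radical acts faithfully on $V^{\rm ss}$. By Lemma 4.2, the image of $G$ in this quotient is reductive, and uniformly so is the image of $G_v$. Hence every semisimple representation of $\mathcal G$ is semisimple under these subgroups.

*Step 1: normality.* Let $\mathcal N$ be the smallest closed normal subgroup of $\mathcal G$ containing $G$. By Lemma 4.3(1), $G$ and $\mathcal N$ have the same invariants in every representation of $\mathcal G$. By Lemma 4.4, they stabilize the same lines. By Chevalley's theorem, $G$ is the stabilizer in $\mathcal G$ of some line. So $G=\mathcal N$.

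*Step 2: $G_v\subset G$.* Apply Lemma 4.3(2) to a faithful representation of $\mathcal G/G$.

*Step 3: $G^u\subset G_v$.* Put $D=(4n)^{3n^2}$. Let $W_D$ be the space of polynomial functions of degree at most $D$ on $\mathrm{End}(V)$, with $\mathcal G$ acting by right translation. Let $W$ be any exterior power of $W_D$.

The representation $\mathrm{Hom}(W^{\rm ss},W)^\vee$ is a subquotient of a sum of tensor products of at most $b$ copies of $V$ and $V^\vee$, where $b$ depends only on $n$. By Lemma 3.1, the corresponding object is singular in the $b$-fold sum of $Z\cup(-Z)\cup\{0\}$. This set depends only on $Z$ and $n$.

Apply Lemma 4.1 to this set. Uniformly, the invariants of $G_v$ and of $G$ in $\mathrm{Hom}(W^{\rm ss},W)$ have the same dimension. By Step 2 they coincide. Lemma 4.4, applied to all exterior powers, now shows that every $G_v$-stable subspace of $W_D$ is $G$-stable.

Let $\widetilde H\supset G_v$ be given by (H), and let $I\subset W_D$ consist of the polynomials vanishing on $\widetilde H$. The stabilizer of $I$ in $\mathrm{GL}(V)$ is $\widetilde H$. Since $I$ is $G_v$-stable, it is $G$-stable. Therefore $G\subset\widetilde H$, and $G^u\subset\widetilde H^u\subset G_v$.

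*Step 4.* By (W), $G_v^0$ is generated by unipotent elements, so it lies in $G^u$. As $G^u$ is connected, $G_v^0=G^u$. ∎

**Proof of Theorem A.** Apply Lemma 2.1 to $(\pi,f)\colon X\to\mathbb A^1_S$. After shrinking $S$, all the complexes $K=(\pi,f)_!\mathcal L_\alpha$, for all $\alpha$ and $\ell$, are adapted to a single $Z$. Here we use that $R_\alpha$ is étale over $R$.

Put $P={}^pH^i\Pi K$. By the projection formula and Lemma 3.2,
$$E_v(P)=\mathcal F_v,\qquad E_{\rm dR}(P)=\mathcal V .$$
So $\mathcal F_v$ is lisse, $\mathcal V$ is a connection, and their ranks agree. By [Ka01, Theorem 12], this rank is bounded in terms of the number and degrees of the polynomials defining the family and the number of variables. The bound is independent of $\alpha$, $\ell$ and $v$. Theorem 4.5 now applies, and we take $U=S[1/r]$. ∎

## 5. Stationary phase along the ray

It remains to locate $G_v/G^u$ inside $G/G^u$. Keep the setting of §3.2, with $P$ singular in a finite étale $Z$. Put $\mathcal V=E_{\rm dR}(P)$, and let $\overline F\subset\mathbb C$ be the algebraic closure of the fraction field of $R$.

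On a finite étale cover where $\mathcal V$ has Galois group $G^0$, a character $\xi$ of $G^0$ defines a rank-one connection $\mathcal V_\xi$.

**Proposition 5.1.** *For each $\xi$ there are such a cover $S'$ of a dense open subset of $S_{\overline F}$ and a function $g\in\mathcal O(S')$ such that $\mathcal V_\xi\cong e^g$. One can take for $g$ a rational linear combination of the branches of $Z$.*

*Proof.* Call an object of a Tannakian category *toric* if the identity component of its group is a torus. Exact tensor functors preserve this property.

*Step 1: a toric object.* By Theorem 4.5, $G^0$ is normal in $\mathcal G^0$. Modulo unipotent radicals, it is a connected normal subgroup of a connected reductive group. Its connected centre then lies in the connected centre of that group. So some power $\xi^N$, with $N\ge1$, extends to a character of $\mathcal G^0$.

Induce this character to $\mathcal G$, and let $Q\in\langle P\rangle$ be the corresponding object. It is toric, and the restriction of $\omega(Q)$ to $G^0$ contains $\xi^N$.

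*Step 2: restriction to the ray.* Let $A$ be an analytic perverse sheaf on $\mathbb C$ with $\mathrm{pr}_!A=0$. Let $\mathcal R(A)$ be the restriction to $\mathbb G_m$ of the Fourier transform of $\mathrm{RH}(A)$. This is the connection whose fibre at $t$ is $H^0_c(\mathbb A^1,\mathrm{RH}(A)\otimes e^{tx})$.

The functor $\mathcal R$ is an exact tensor functor. It is fully faithful, because the Fourier transform is an equivalence and the condition $\mathrm{pr}_!A=0$ says that the transform is extended by zero at $t=0$. The stationary phase formula [Ma] gives two facts:

- $\mathcal R(A)$ is regular singular at $t=0$;
- at $t=\infty$ it is formally a direct sum of terms $e^{ct}\otimes(\text{regular})$, where $c$ runs through the singular points of $A$.

Now $\mathcal R(Q_{s_0})$ is toric. After a substitution $t=z^m$ it becomes a direct sum of rank-one connections $e^{h(z)}z^\beta$, where $h$ is a Laurent polynomial without constant term. The two facts force $h=cz^m$, with $c$ a singular point of $Q_{s_0}$. Taking the direct image under $z\mapsto z^m$, we find that $\mathcal R(Q_{s_0})$ is a direct sum of connections $e^{ct}t^\gamma$.

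Let $\mathcal K_{c,\kappa}$ be the $*$-extension, shifted by $1$, of the rank-one local system on $\mathbb C\setminus\{c\}$ with monodromy $\kappa$. Then $\mathcal R(\mathcal K_{c,\kappa})=e^{ct}t^\gamma$, where $t^\gamma$ has monodromy $\kappa^{-1}$. By full faithfulness, $Q_{s_0}$ is a direct sum of objects $\mathcal K_{c,\kappa}$.

*Step 3: descent.* Recall that $s_0$ lies above $\eta$. By Lemma 3.1, each $c$ that occurs is an integer combination of branches of $Z$. In particular it is algebraic over the function field of $S$.

Each $\kappa$ is an eigenvalue of a local monodromy of $Q_\eta$. The function field of $S$ is finitely generated, so Grothendieck's local monodromy theorem [ST, Appendix] shows that $\kappa$ is a root of unity.

The objects $\mathcal K_{c,\kappa}$ are therefore defined $\ell$-adically over a finite extension of that field, as translates of Kummer objects. They have dimension one and are pairwise non-isomorphic. So evaluation gives an isomorphism
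$$\bigoplus_{c,\kappa}\mathcal K_{c,\kappa}\otimes\mathrm{pr}^*L_{c,\kappa}\xrightarrow{\ \sim\ }Q,\qquad L_{c,\kappa}=\mathcal H^0\,\mathrm{pr}_*R\mathcal Hom(\mathcal K_{c,\kappa},Q).$$
Spread this out over a finite étale cover $S_1$ of a dense open subset of $S$. We may assume that the $c$ are regular functions and the $L_{c,\kappa}$ are lisse. After a finite extension and a localization of $R$, we may also assume that $S_1$ has geometrically connected fibres. On $S_{1,\mathbb C}$ we get
$$E_{\rm dR}(Q)\cong\bigoplus_{c,\kappa}e^c\otimes\mathrm{RH}(L_{c,\kappa}).$$

*Step 4: the regular factors are finite.* Both $E_{\rm dR}(Q)$ and $e^c$ are toric, so $\mathrm{RH}(L_{c,\kappa})$ is toric. It is also regular, so its Galois group is the geometric monodromy group of $L_{c,\kappa}$ over $\mathbb C$. By (T), this is a geometric monodromy group over a suitable finite field. By (W), its identity component is generated by unipotent elements. Being a torus, that component is trivial.

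So on a further finite étale cover, $E_{\rm dR}(Q)$ is a direct sum of connections $e^c$. It contains $\mathcal V_\xi^{\otimes N}$, which is therefore one of the $e^c$. Then $\mathcal V_\xi\otimes e^{-c/N}$ has finite order, and becomes trivial on one more finite étale cover. All these covers descend from $\mathbb C$ to $\overline F$. Take $g=c/N$. ∎

## 6. Proof of Theorem B

Let $P$ be as in the proof of Theorem A.

*Step 1: the exponents.* Apply Proposition 5.1, for one auxiliary $\ell$, to a basis of the lattice $\Xi$. Pass to a common Galois cover, with group $\Delta$, and spread it out to $U'\to U_{R'}$. This gives a homomorphism $\xi\mapsto g_\xi$ with $\mathcal V_\xi\cong e^{g_\xi}$.

Enlarging $R'$, assume that $|\Delta|$ is invertible and that there is a point $s_1\in U'(R')$. Subtract constants so that
$$\sum_{\sigma\in\Delta}g_\xi(\sigma s_1)=0 .$$
We have $e^g\cong e^{g'}$ exactly when $g-g'$ is constant, so this normalization determines $g_\xi$. Distinct characters give non-isomorphic connections, so $\xi\mapsto g_\xi$ is injective. This proves (1).

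The group $\Delta$ permutes the connections $\mathcal V_\xi$ and preserves the normalization. So it preserves the lattice of functions $g_\xi$, and hence acts on $\Xi$ and on the torus $T=G^0/G^u$. Note also that if $g_\xi$ is constant on a fibre $U'_\phi$, then it is zero there.

Localize $R'$ so that $U'$ has a relative normal crossings compactification. The pole orders of all the $g_\xi$ along the boundary are bounded by one integer $b_0$, because this holds for a basis. Invert the primes up to $b_0$.

*Step 2: enlarging the object.* Put $\mathcal H=T\rtimes\Delta$. Let $W=\bigoplus_\xi W_\xi$ be a representation of $\mathcal H$, decomposed into weight spaces. Write $\delta_g$ for the constant sheaf on the graph of $g$.

The sheaf $\bigoplus_\xi W_\xi\otimes\delta_{g_\xi}$ on $\mathbb A^1_{U'}$ is $\Delta$-equivariant. Descend it to $\mathbb A^1_U$, apply $\Pi$, and call the result $\mathsf B(W)$. Since $\delta_g*\delta_{g'}=\delta_{g+g'}$, this defines an exact tensor functor
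$$\mathsf B\colon\mathrm{Rep}(\mathcal H)\to\mathcal P(U_{R'[1/\ell]}).$$
Its realizations are the descents of $\bigoplus W_\xi\otimes e^{g_\xi}$ and of $\bigoplus W_\xi\otimes\mathcal L_\psi(g_\xi)$.

Fix a faithful $W$, and put $P'=P\oplus\mathsf B(W)$. Denote its groups by $\mathcal G'$, $G'$, $M'$ and $G'_v$. The projection $\rho\colon\mathcal G'\to\mathcal G$ maps $G'$, $M'$ and $G'_v$ onto $G$, $M$ and $G_v$.

The dimension of $P'$ is independent of $\ell$, and $P'$ is singular in a set independent of $\ell$. After shrinking $U$ and localizing $R'$ once more, Theorem 4.5 gives
$$G'^u\subset G'_v\subset G'\qquad\text{for all }\ell,\iota,v.\tag{6.1}$$

*Step 3: characteristic zero.* The functor $\mathsf B$, together with the chosen lift of $s_0$ to $U'$, gives a homomorphism $\beta\colon\mathcal G'\to\mathcal H$. The solutions $\exp(g_\xi)$ are single-valued on $U'(\mathbb C)$ and are permuted by $\Delta$. Using them as bases, we get $\beta(M')=\Delta$.

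The kernel of $G'\to\Delta$ is the Galois group of $E_{\rm dR}(P')$ on $U'_{\mathbb C}$. There this connection is $\mathcal V\oplus\bigoplus W_\xi\otimes\mathcal V_\xi$. So $\rho$ identifies the kernel with $G^0$, and $\beta$ restricts on it to the quotient map $G^0\to T$. We obtain an exact sequence
$$1\to G'^u\to G'\xrightarrow{\ \beta\ }T\rtimes\Delta\to1.\tag{6.2}$$

*Step 4: characteristic $p$.* Let $T_v\subset T$ be the common kernel of the characters in $\Xi_v$. Write $\psi(y)=\psi_p(\mathrm{Tr}(\lambda y))$, with $\psi_p$ a nontrivial character of $\mathbb F_p$ and $\lambda\in k^\times$.

Let $\widetilde U\to U'_{\bar k}$ be the scheme of homomorphisms $y\colon\Xi/\Xi_v\to\mathbb G_a$ satisfying
$$y(\xi)^p-y(\xi)=\lambda g_\xi\qquad\text{for all }\xi .$$
It is a torsor under $\mathrm{Hom}(\Xi/\Xi_v,\mathbb F_p)$, which $\psi_p$ identifies with $T_v$. The action of $\Delta$ lifts to $\widetilde U$. Thus $\widetilde U\to U_{\bar k}$ is a torsor under $T_v\rtimes\Delta$, and $E_v\mathsf B$ is geometrically the functor of associated local systems.

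We claim that $\widetilde U$ is connected. Otherwise $\lambda g_\xi=h^p-h$ for some $\xi\notin\Xi_v$ and some rational function $h$ on $U'_{\bar k}$. A pole of $h$ would give $g_\xi$ a pole of order at least $p>b_0$. So $h$ is constant, and then $g_\xi$ is constant on the fibre. By Step 1 it is zero there, which contradicts $\xi\notin\Xi_v$.

Consequently $\beta(G'_v)$ is conjugate in $\mathcal H$ to $T_v\rtimes\Delta$.

*Step 5: conclusion.* By (6.2), the conjugating element lifts to $G'$. By (6.1), $G'_v$ is then conjugate to the full preimage of $T_v\rtimes\Delta$ in $G'$. Since $\beta(M')=\Delta$, this preimage is the product of $M'$ and the preimage of $T_v$. Applying $\rho$ gives
$$G_v=M\cdot\bigcap_{\xi\in\Xi_v}\ker\xi$$
up to conjugacy. Finally, Step 3 shows that $MG^0=G$. So $G_v=G$ when $\Xi=0$. ∎

## 7. Proof of Corollary C

By purity and (W), the group $G^u=G_v^0$ is reductive. It contains the unipotent radical of $G$, so $G$ is reductive.

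The group $\mathcal G^+=\mathbb G_m\cdot\mathcal G\subset\mathrm{GL}_n$ normalizes $G$, by Theorem 4.5. Choose a maximal compact subgroup $\mathsf K^+$ of $\mathcal G^+$, and a basis in which $\mathsf K^+\subset\mathrm U(n)$. Then $\mathsf K=\mathsf K^+\cap G$ is maximal compact in $G$ and normal in $\mathsf K^+$.

Put $q=\#k$. The semisimple part of $q^{-w/2}\mathrm{Frob}_s$ lies in $\mathcal G^+$ and has eigenvalues of modulus one. It is therefore conjugate in $\mathcal G^+$ to an element $\Theta_s\in\mathsf K^+$. For large $p$ the set $U_\phi(k)$ is nonempty. Let $\gamma_v$ be any one of the $\Theta_s$.

By the Peter–Weyl theorem we may assume that $\Phi$ is the character of an irreducible algebraic representation $W$ of $\mathrm{GL}_n$. Its restriction to $\mathcal G$ corresponds to an object $Q\in\langle P\rangle$. For large $p$, Lemma 4.1 shows that $W_{G_v}=W_G$, and that the Betti numbers of $E_vQ$ on a fixed dense open set do not depend on $v$. The complement of that open set has $O(q^{d-1})$ points.

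The trace formula and Deligne's bound [De80, 3.3.1] now give
$$\frac1{\#U_\phi(k)}\sum_s\mathrm{Tr}(\Theta_s\mid W)=\mathrm{Tr}(\gamma_v\mid W_G)+O(q^{-1/2}),$$
with a constant independent of $v$. The main term equals $\int_{\mathsf K}\mathrm{Tr}(\gamma_vg\mid W)\,dg$. ∎
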